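\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fii}{\mathfrak{i}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\ord}{\mathrm{ord}}

\title{Optimal Bounds for Base Loci\\ under Finite Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent{\bf Abstract.} Let a finite group $G$ act on an
$n$-dimensional complex projective manifold $M$ and on an ample line bundle
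$A$. Paoletti gave a condition on characters under which an isotypic subseries
of $|A^{\otimes N}|$ is free at a given point for $N\gg0$. We replace $N\gg 0$
by an explicit and optimal bound, beyond which the base locus is determined
exactly. The proof rests on a numerical criterion for separating orbits. For
the trivial group, the criterion shows that $K_M+(n+r)A$ separates any $r$
points. The case $r=1$ is Fujita's freeness conjecture, recently proved by
OpenAI, and the case $r=2$ is the injectivity part of Fujita's very ampleness
conjecture.\par}

\section{Introduction}

Let $M$ be a connected complex projective manifold of dimension $n\ge1$, and
let $A$ be an ample line bundle on $M$. Suppose that a finite group $G$ acts
holomorphically on $M$ and that the action is linearized on $A$. Denote by
$V_i$ the irreducible representations of $G$, by $\chi_i$ their characters, and
by $H^0(M,A^{\otimes N})_i$ the isotypic component of type $V_i$. The
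stabilizer $G_x$ of $x\in M$ acts on the fibre $A_x$ by a character
$\alpha_x$. As in \cite{pao}, put
$$\gamma_{i,N}(x)=\sum_{g\in G_x}\alpha_x(g)^N\,\overline{\chi_i(g)},
\qquad B_{i,N}=\{x\in M:\gamma_{i,N}(x)=0\}.$$

The main theorem of \cite{pao} says that if $\gamma_{i,N}(x)\ne0$, and $N$ is
large enough in its class modulo $|G|$, then some section in
$H^0(M,A^{\otimes N})_i$ does not vanish at $x$. It is proved there, more
generally, for almost complex quantizations of symplectic manifolds. The proof
uses Szeg\"o kernel asymptotics and gives no bound on $N$. Here we find the
best bound in the projective case.

We write numerical classes additively. Fix a real number $a$, possibly
negative, such that $aA-K_M$ is nef. Let $e$ be the least positive integer with
$\alpha_x^e=1$ for all $x\in M$; it divides the exponent of $G$.

\begin{thm}\label{thm:main}
Let $x\in M$ and suppose that
$$N>a+\min\{\,n-1+|G\cdot x|,\ ne\,\}.$$
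Then, for every $i$, there is $s\in H^0(M,A^{\otimes N})_i$ with $s(x)\neq0$ if
and only if $\gamma_{i,N}(x)\ne0$.

The same holds for $K_M\otimes A^{\otimes N}$, with $a$ replaced by $0$ and
$\alpha_x^N$ replaced by the character of $G_x$ on the fibre of
$K_M\otimes A^{\otimes N}$.
\end{thm}

Letting $x$ vary, we obtain at once:

\begin{cor}\label{cor:bs}
If $N>a+\min\{n-1+|G|,\,ne\}$, then for every $i$
$${\rm Bs}\big(|H^0(M,A^{\otimes N})_i|\big)=B_{i,N}.$$
\end{cor}

Neither term in the minimum can be lowered, in any dimension.

\begin{prop}\label{prop:sharp}
Let $n\ge1$ and $m\ge3$. There is an example with $|G|=m$ in which the
conclusion of Corollary \ref{cor:bs} fails for $N=a+n-1+|G|$. There is also an
example with $e=m$ in which it fails for $N=a+ne$.
\end{prop}

Next, let $\Phi_{i,N}$ be the rational map defined by
$H^0(M,A^{\otimes N})_i$. In \cite{pao} it is shown to separate orbits for
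$N\gg0$, on suitable compact sets, when $G$ is abelian or $V_i$ is trivial.
These restrictions can be removed.

\begin{prop}\label{prop:orbits}
If $N>a+\min\{n-1+2|G|,\,(n+1)e\}$, then for every $i$ the map $\Phi_{i,N}$ is
regular on $M\setminus B_{i,N}$, and it takes different values at points of
$M\setminus B_{i,N}$ lying in different orbits.
\end{prop}

The positive statements above come from a single numerical criterion. Let
$\pi:M\to Q=M/G$ be the quotient map. Since all stabilizers act trivially on
the fibres of $A^{\otimes e}$, we have $A^{\otimes e}=\pi^*H$ for an ample line
bundle $H$ on $Q$. For an irreducible subvariety $Y\subseteq Q$ of dimension
$d$, set $A^d\cdot Y=e^{-d}(H^d\cdot Y)$. We say that a line bundle $F$
\emph{separates} a finite set $\Sigma\subset M$ if
$H^0(M,F)\to\bigoplus_{x\in\Sigma}F_x$ is surjective.

\begin{thm}\label{thm:crit}
Let $S\subset Q$ be finite, and let $w_1,\dots,w_n$ be positive real numbers
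such that
\begin{equation}\label{eq:hyp}
w_1\cdots w_d\,(A^d\cdot Y)\ \ge\ |S\cap Y|
\end{equation}
for every $d\ge1$ and every irreducible $d$-dimensional subvariety
$Y\subseteq Q$. If $F$ is a line bundle on $M$ and
$F-K_M-(w_1+\dots+w_n)A$ is ample, then $F$ separates $\pi^{-1}(S)$.
\end{thm}

For the trivial group this has the following consequences.

\begin{cor}\label{cor:points}
If $k\ge n+r$, then $K_M+kA$ separates every set of $r$ points. In particular,
$|K_M+(n+2)A|$ defines an injective morphism.
\end{cor}

\begin{cor}\label{cor:num}
Let $x\in M$. If $A^n>n^n$, and $A^d\cdot Y\ge n^d$ for every irreducible
subvariety $Y\ni x$ of dimension $d\geq 1$, then $K_M+A$ is free at $x$.
\end{cor}

The bound $n+r$ is optimal, as $r$ collinear points of $\mathbb{P}^n$ show. On
a surface, the weights $(1/2,2/5)$ and $(2/3,3/10)$ give back the numerical
bounds of Reider \cite{rei} for one and for two points.

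The closest earlier result is the proof by OpenAI \cite{oai} of Fujita's
freeness conjecture \cite{fuj}. This is the case $r=1$ of Corollary
\ref{cor:points}, or the adjoint case of Theorem \ref{thm:main} for the trivial
group; it makes no assertion about separation of points. Angehrn and Siu
\cite{as} proved separation of $r$ points for $k>n(n+2r-1)/2$. Han \cite{han}
obtained freeness for $k\ge1.78\,n$, together with results on point
separation. To our knowledge, Corollary \ref{cor:points} for $r\ge2$, and the
numerical form of Fujita's conjecture in Corollary \ref{cor:num}, were not
known in arbitrary dimension.

Our proof does not use the theorem of \cite{oai}, but it draws on several
earlier ideas. Cutting down a centre step by step, and specializing from its
general point, is the method of \cite{as}. The numbers $P_k$ below are a
variant of the deficit of Ein and Helmke \cite{ein,hel}. Sums of orders over a
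basis come from \cite{fo,bj}, and bases adapted to two filtrations from
\cite{az}. The use of the summation formula to add valuations follows
\cite{xz}. Optimizing over bases and valuations in a fixed degree, and encoding
bounds on orders by one ideal over a flag variety, are features of \cite{oai}.

In place of the exponential functional of \cite{oai}, we use a finite sequence
of linear ones, defined on tuples of valuations. We estimate the deficit with
the unequal weights $w_\nu$. Finally, we choose the bases adapted to a
hyperplane at infinity, which saves a factor $d/(d+1)$ on a centre of dimension
$d$. This saving makes the bound sharp.

The argument is algebraic and says nothing about non-integrable almost complex
structures. It also does not separate tangent vectors, so it does not prove the
full very ampleness conjecture.

\section{Proofs}

We first deduce Theorem \ref{thm:main} and Proposition \ref{prop:orbits} from
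Theorem \ref{thm:crit}, whose proof is independent of them.

\bigskip

\noindent{\it Proof of Theorem \ref{thm:main}.}
Let $F=A^{\otimes N}$. If $N>a+W$, then $F-K_M-WA$ is ample. We apply Theorem
\ref{thm:crit} in two ways. For the trivial group, take $S=G\cdot x$ and the
weights $(|G\cdot x|,1,\dots,1)$; then (\ref{eq:hyp}) holds because
$A^d\cdot Y\ge1$. For the group $G$, take $S=\{\pi(x)\}$ and the weights
$(e,\dots,e)$; then (\ref{eq:hyp}) holds because $A^d\cdot Y\ge e^{-d}$. Under
the hypothesis on $N$, one of the two applications shows that the equivariant
map
$$H^0(M,F)\longrightarrow\bigoplus_{y\in G\cdot x}F_y
={\rm Ind}_{G_x}^G(\alpha_x^N)$$
is surjective. It is then surjective on each isotypic component.

By Frobenius reciprocity, $V_i$ has multiplicity $\gamma_{i,N}(x)/|G_x|$ in the
target. If this is zero, every section of type $V_i$ vanishes at $x$.
Otherwise some section of type $V_i$ is nonzero at a point of the orbit, and a
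translate of it is nonzero at $x$. The proof for $F=K_M\otimes A^{\otimes N}$
is identical. \qed

\bigskip

\noindent{\it Proof of Proposition \ref{prop:sharp}.}
Take $M=\mathbb{P}^n$, $A=\cO(1)$ and $a=-n-1$, with homogeneous coordinates
$X_0,\dots,X_n$. Let $G=\mu_m$ act by scaling $X_n$. The character of
$X_n^{m-1}$ does not occur in degree $m-2=a+n-1+|G|$. Next let $G=\mu_m^n$ act
by scaling $X_1,\dots,X_n$, so that $e=m$. The character of
$(X_1\cdots X_n)^{m-1}$ does not occur in degree $n(m-1)-1=a+ne$. In both cases
the corresponding base locus is $M$. However $B_{i,N}\neq M$, since a general
point has trivial stabilizer. \qed

\bigskip

\noindent{\it Proof of Proposition \ref{prop:orbits}.}
Regularity follows from Corollary \ref{cor:bs}. Let $x,y\notin B_{i,N}$ lie in
different orbits. Use the weights $(2|G|,1,\dots,1)$ for the trivial group, or
$(2e,e,\dots,e)$ for $G$. Theorem \ref{thm:crit} then shows that
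$A^{\otimes N}$ separates $G\cdot x\cup G\cdot y$. Passing to isotypic
components as above, we find a section of type $V_i$ that is nonzero at $x$ and
vanishes on $G\cdot y$. \qed

\bigskip

The proof of Theorem \ref{thm:crit} needs some notation and four lemmas. We may
replace $A$ by $A^{\otimes p}$ and $w_\nu$ by $w_\nu/p$, and then increase the
$w_\nu$ slightly. So we assume that $A=\pi^*\cO_Q(1)$ for a projective
embedding of $Q$, that $A^d\cdot Y=\deg Y$, and that the $w_\nu$ are rational.
Put $W=\sum w_\nu$ and $r=|S|\geq 1$. Choose
$\bx=(x_1,\dots,x_r)\in M^r$ with $S=\{\pi(x_1),\dots,\pi(x_r)\}$.

Remove from $Q$ a hyperplane missing $S$. Call the resulting affine variety
$Q^\circ$, and put $U=\pi^{-1}(Q^\circ)$. Let
$R=\cO(Q^\circ)\subseteq\cO(U)$, and let $R_m\subset R$ consist of the
restrictions of polynomials of degree at most $m$. Elements of $R_m$ extend to
sections of $A^{\otimes m}$. An ideal of $R$ will also stand for the ideal it
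generates on $U$.

By a \emph{valuation} we mean either $\lambda\,\ord_D$, with
$\lambda\in\mathbb{Q}_{>0}$ and $D$ a prime divisor over $U$, or the trivial
valuation, whose centre is $U$. Let $\ell(v)$ be the log discrepancy. It is
homogeneous in $v$, and is positive unless $v$ is trivial. We set
$v(0)=+\infty$. For $z\in U$, let $\Val_z$ be the set of valuations whose
closed centre contains $z$.

Given nonzero ideals $\fa_1,\dots,\fa_q$ on $U$ and
$c\in\mathbb{R}^q_{\ge0}$, write $\fa^c=\prod\fa_l^{c_l}$. This is \emph{klt at
$z$} if $\sum c_lv(\fa_l)<\ell(v)$ for every nontrivial $v\in\Val_z$.
Equivalently, the multiplier ideal $\cJ(\fa^c)$ is trivial near $z$. We use
three known results.

\begin{itemize}
\item \emph{The summation formula} (\cite{tak}, \cite[Corollary 2]{jm}). For
$\lambda>0$,
$$\cJ\big((\fa_1+\dots+\fa_q)^\lambda\big)
=\sum_{c\ge0,\ c_1+\dots+c_q=\lambda}\cJ(\fa^c).$$
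\item \emph{Semicontinuity} (\cite{dk}, \cite[\S9.5.D]{laz}). If $\fb_\tau$ is
an algebraic family of ideals on $U$ and $\lambda>0$, the pairs $(z,\tau)$ such
that $\fb_\tau^\lambda$ is not klt at $z$ form a Zariski closed set.
\item \emph{Nadel vanishing} (\cite[\S9.4]{laz}). Let $\fa_l$ be nonzero ideals
on $M$ with $\fa_l\otimes A^{\otimes\delta_l}$ globally generated. If
$F-K_M-(\sum c_l\delta_l)A$ is ample, then $H^1(M,F\otimes\cJ(\fa^c))=0$.
\end{itemize}

\begin{lem}\label{lem:minimax}
Let $z\in U$, $0\ne b\in\mathbb{Q}^q_{\ge0}$ and $\lambda>0$. Put
$\fb=\sum_{b_l>0}\fa_l^{p/b_l}$, where the integer $p>0$ makes all exponents
integral. The following are equivalent:
\begin{itemize}
\item[\rm(i)] some $v\in\Val_z$ has $\ell(v)\le\lambda$ and $v(\fa_l)\ge b_l$
for all $l$;
\item[\rm(ii)] for every $c\ge0$ with $b\cdot c=\lambda$, the product $\fa^c$
is not klt at $z$;
\item[\rm(iii)] $\fb^{\lambda/p}$ is not klt at $z$.
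\end{itemize}
Moreover, for any $u,v\in\Val_z$ there is $v'\in\Val_z$ with
\begin{equation}\label{eq:add}
\ell(v')\le\ell(u)+\ell(v),\qquad
v'(\fa_l)\ge u(\fa_l)+v(\fa_l)\quad(1\le l\le q).
\end{equation}
\end{lem}

\noindent{\it Proof.}
Clearly (i) implies (ii). By the summation formula, $\cJ(\fb^{\lambda/p})$ is a
sum of ideals $\cJ(\fa^c)$ with $b\cdot c=\lambda$. Under (ii) all of these
vanish at $z$, which gives (iii). Under (iii), some nontrivial $v\in\Val_z$ has
$(\lambda/p)\,v(\fb)\ge\ell(v)$. Rescaling so that $v(\fb)=p$ gives (i).

For the last assertion put $b_l=u(\fa_l)+v(\fa_l)$ and
$\lambda=\ell(u)+\ell(v)$. We may assume that $u$ and $v$ are nontrivial and
that $b\ne0$. If $b\cdot c=\lambda$, then either
$\sum c_lu(\fa_l)\ge\ell(u)$ or $\sum c_lv(\fa_l)\ge\ell(v)$. Thus (ii) holds,
and (i) provides $v'$. \qed

\bigskip

For $\bz\in U^r$ put $\Val_\bz=\prod_j\Val_{z_j}$. For a tuple
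$\bv=(v_1,\dots,v_r)$ define
$$\bv(\fa)=\min_jv_j(\fa),\qquad \ell(\bv)=\max_j\ell(v_j).$$

A \emph{block} consists of a nonempty reduced closed subset
$Z\subseteq Q^\circ$ and an integer $m\geq 0$. Its \emph{space} is
$E=R_m|_Z$. If $s$ is a nonzero element or a nonzero subspace of $E$, let
$\fii(s)\subseteq R$ be the ideal generated by $I_Z$ and the lifts of $s$. The
function $s\mapsto\bv(\fii(s))$ defines a decreasing filtration of $E$. The
\emph{trace} of the block is
\begin{equation}\label{eq:trace}
T(\bv)=\max_{\text{bases }(s_l)}\ \sum_l\bv(\fii(s_l))
=\max_{\text{complete flags }(\mathcal{F}_l)}\ \sum_l\bv(\fii(\mathcal{F}_l)).
\end{equation}
The first maximum is attained by every basis \emph{adapted} to the filtration,
that is, such that each step is spanned by part of the basis. To see that the
two maxima agree, order a basis by decreasing value. Recall that any two
filtrations of a finite-dimensional space have a common adapted basis.

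In the next three lemmas, $T_0,\dots,T_k$ are the traces of finitely many
blocks.

\begin{lem}\label{lem:add}
Let $\bu,\bv\in\Val_\bz$, and let finitely many nonzero ideals $\fa$ be given.
There is $\bv'\in\Val_\bz$ such that, for all $h$, $j$ and $\fa$,
$$\ell(\bv')\le\ell(\bu)+\ell(\bv),\quad T_h(\bv')\ge T_h(\bu)+T_h(\bv),\quad
v_j'(\fa)\ge u_j(\fa)+v_j(\fa).$$
\end{lem}

\noindent{\it Proof.}
In each block choose a basis adapted to both $\bu$ and $\bv$. For each $j$,
apply (\ref{eq:add}) to $u_j$ and $v_j$, using the given ideals and the ideals
$\fii(s)$ of all the basis elements. Then
$\bv'(\fii(s))\ge\bu(\fii(s))+\bv(\fii(s))$, and we sum over each basis. \qed

\begin{lem}\label{lem:finite}
There is a finite set $\mathcal{E}\subset\Val_\bx$ with the following property.
For any $t_0,\dots,t_k\ge0$, the inequality $\sum t_hT_h\le\ell$ holds on
$\Val_\bx$ as soon as it holds on $\mathcal{E}$.
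\end{lem}

\noindent{\it Proof.}
Fix a complete flag in each block. List the ideals of their members as
$\fa_1,\dots,\fa_q$, and take a log resolution of these. For each component $D$
of its normal crossing divisor, consider the vector
$\big(\ord_D(\fa_l)/\ell(\ord_D)\big)_l$. Let $\Pi_j$ be the set of
$b\in\mathbb{R}_{\geq 0}^q$ bounded above, coordinate by coordinate, by a
convex combination of $0$ and of the vectors of those $D$ whose image contains
$x_j$. This is a rational polytope.

Every valuation $v$ satisfies
$$v(\fa_l)=\sum_Dv(D)\,\ord_D(\fa_l),\qquad
\ell(v)\ge\sum_Dv(D)\,\ell(\ord_D).$$
Hence $(v(\fa_l))_l\in\Pi_j$ if $v\in\Val_{x_j}$ and $\ell(v)\le1$. Conversely,
by repeated use of (\ref{eq:add}), for each rational $b\in\Pi_j$ some
$v\in\Val_{x_j}$ has $\ell(v)\le1$ and $v(\fa_l)\ge b_l$ for all $l$.

As the flags vary, the $\fa_l$ move in an algebraic family. Resolve over the
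generic point of the parameter space, spread out, and use Noetherian induction.
This shows that the resolutions can be chosen so that only finitely many
vectors occur. So only finitely many polytopes $\Pi=\bigcap_j\Pi_j$ occur. For
each of them, fix flags giving rise to it. For each vertex $b$ of $\Pi$, put in
$\mathcal{E}$ a tuple $\bu$ with $\ell(\bu)\le1$ and $\bu(\fa_l)\ge b_l$ for
all $l$.

Suppose that $\sum t_hT_h\le\ell$ on $\mathcal{E}$. Let $c_l=t_h$ when $\fa_l$
belongs to the $h$-th block. Then $c\cdot b\le1$ at every vertex, and hence on
every $\Pi$. By (\ref{eq:trace}), $\sum t_hT_h(\bv)\le1$ whenever
$\bv\in\Val_\bx$ and $\ell(\bv)\le1$. The claim follows by homogeneity. \qed

\bigskip

Given nonconstant $f_1,\dots,f_n\in R$ and $\bu\in\Val_\bz$, put
$$\rho_\bz(\bu)=\min_{j,\nu}\ \frac{u_j\big(f_\nu-f_\nu(z_j)\big)}{w_\nu}.$$
Let $\phi=\sum t_hT_h$ with $t_h\ge0$, and let $P\ge0$. We call $\bz\in U^r$
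\emph{$(\phi,P)$-singular} if
$$\phi(\bu)+P\rho_\bz(\bu)>\ell(\bu)\quad\text{for some }\bu\in\Val_\bz.$$

\begin{lem}\label{lem:special}
Let $C\subseteq U^r$ be closed and irreducible. If the points of a dense open
subset of $C$ are $(\phi,P)$-singular, then all points of $C$ are.
\end{lem}

\noindent{\it Proof.}
Fix nonnegative rational numbers $b_{h,l}$ and $b$ with
$\sum_{h,l}t_hb_{h,l}+Pb>1$. Consider the following condition on $\bz$ and on
complete flags $(\mathcal{F}_{h,l})_l$ in the blocks: for each $j$, some
$u_j\in\Val_{z_j}$ satisfies
$$\ell(u_j)\le1,\qquad u_j(\fii(\mathcal{F}_{h,l}))\ge b_{h,l},\qquad
u_j(f_\nu-f_\nu(z_j))\ge b\,w_\nu$$
for all $h,l,\nu$. By Lemma \ref{lem:minimax}(iii) and semicontinuity, the
condition is Zariski closed. Flag varieties are projective, so its projection
to $U^r$ is closed too.

By (\ref{eq:trace}), the set of $(\phi,P)$-singular points is the union of
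these countably many closed sets. Over $\mathbb{C}$, one of them must therefore
contain $C$. \qed

\bigskip

\noindent{\it Proof of Theorem \ref{thm:crit}.}
Choose $\epsilon>0$ such that $F-K_M-(1+\epsilon)^2WA$ is ample.

\medskip

\noindent{\it Step 1: cutting down the centres.}
We construct blocks with traces $T_k$, numbers $t_k\ge0$, and tuples
$\bv^k\in\Val_\bx$, such that $\phi_k=\sum_{h<k}t_hT_h$ satisfies
\begin{equation}\label{eq:state}
\phi_k\le\ell\ \text{ on }\Val_\bx,\qquad \phi_k(\bv^k)=\ell(\bv^k).
\end{equation}
Start with $\phi_0=0$ and the tuple $\bv^0$ of trivial valuations. At stage
$k$, let $C_{k,j}\ni x_j$ be the centre of $v^k_j$, and put
$$Y_{k,j}=\pi(C_{k,j}),\qquad d_{k,j}=\dim Y_{k,j},\qquad
Z_k=\bigcup_jY_{k,j}.$$
If $Z_k$ is finite we stop.

Otherwise let $d=\dim Z_k\ge1$, and let $\Delta$ be the sum of the degrees of
the $d$-dimensional components of $Z_k$. Then
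$$\eta(m):=\dim R_m|_{Z_k}=\frac{\Delta}{d!}\,m^d+O(m^{d-1}).$$
Let $\mu_j(\lambda)$ be the number of monomials of weight less than $\lambda$
in $d_{k,j}$ variables of weights $w_1,\dots,w_{d_{k,j}}$. A $d$-dimensional
component $Y$ of $Z_k$ equals $Y_{k,j}$ for at most $|S\cap Y|$ indices $j$. So
(\ref{eq:hyp}) gives, uniformly for $0<\lambda\le m$,
$$\sum_j\mu_j(\lambda)\le\frac{\Delta}{d!}\,\lambda^d+O(m^{d-1}).$$
Choose an integer $\delta^{(k)}\geq 0$ such that $I_{Z_k}$ is generated by
elements of $R_{\delta^{(k)}}$, and define
\begin{align*}
\sigma_k&=\int_0^m\Big(\eta(m)-\sum_j\mu_j(\lambda)\Big)\,d\lambda
\ \ge\ \frac{\Delta}{d!}\,\frac{d}{d+1}\,m^{d+1}-O(m^d),\\
\kappa_k&=\delta^{(k)}\eta(m)+\sum_{m'=0}^{m-1}\big(\eta(m)-\eta(m')\big)
\ =\ \frac{\Delta}{d!}\,\frac{d}{d+1}\,m^{d+1}+O(m^d).
\end{align*}
Fix $m=m_k$ so large that $\eta(m_k)>r$ and
\begin{equation}\label{eq:cost}
0<\kappa_k\le(1+\epsilon)\,\sigma_k .
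\end{equation}
The $k$-th block is $(Z_k,m_k)$, with space $E_k$ and trace $T_k$.

Since $\dim E_k>r$, some nonzero element of $E_k$ vanishes on $S$. Hence $T_k$
is positive on $(\ord_{x_1},\dots,\ord_{x_r})$. By Lemma \ref{lem:finite},
there is a largest $t_k\ge0$ such that $\phi_{k+1}=\phi_k+t_kT_k\le\ell$ on
$\Val_\bx$. The same lemma gives $\bu\in\Val_\bx$ with
$$T_k(\bu)>0,\qquad\phi_{k+1}(\bu)=\ell(\bu).$$
Apply Lemma \ref{lem:add} to $\bu$ and $\bv^k$, with the ideals of those
$C_{k,j}$ that differ from $U$, and call the result $\bv^{k+1}$. Then
$\phi_{k+1}(\bv^{k+1})\ge\ell(\bv^{k+1})$, so (\ref{eq:state}) holds for $k+1$.
Also $C_{k+1,j}\subseteq C_{k,j}$ for all $j$.

Finally $T_k(\bv^{k+1})>0$, so a nonzero element of $E_k$ vanishes on
$Z_{k+1}$. Thus $Z_{k+1}\ne Z_k$, and $\sum_jd_{k,j}$ has decreased. The
construction therefore stops at some stage $k_*\ge1$, where the centre of
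$v_j^{k_*}$ is $\{x_j\}$ for every $j$.

\medskip

\noindent{\it Step 2: bounding the coefficients.}
Take for $f_1,\dots,f_n$ general linear functions on the affine space
containing $Q^\circ$. For each of the finitely many pairs $(k,j)$, the first
$d_{k,j}$ of them then give local coordinates at a general point of $Y_{k,j}$.
Also, all $n$ of them give local coordinates at a general point of $U$. Put
$$P_k=(1+\epsilon)W-\sum_{h<k}t_h\sigma_h,\qquad C_k=\prod_jC_{k,j}.$$
We claim that, for $0\le k\le k_*$,
\begin{equation}\label{eq:claim}
P_k>0,\ \text{ and every point of $C_k$ is $(\phi_k,P_k)$-singular.}
\end{equation}

Let $k=0$. For general $\bz\in U^r$, let $u_j$ be the monomial valuation giving
weight $w_\nu$ to the coordinate $f_\nu-f_\nu(z_j)$. Then $\rho_\bz(\bu)=1$ and
$\ell(\bu)=W<P_0$. Lemma \ref{lem:special} gives (\ref{eq:claim}).

Assume (\ref{eq:claim}) for some $k<k_*$. Take $\bz\in C_k$ such that each
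$\pi(z_j)$ is a smooth point of $Y_{k,j}$ at which the functions
$f_\nu-f_\nu(z_j)$, $\nu\le d_{k,j}$, are local coordinates. Such points form a
dense open subset of $C_k$. Choose $\bu\in\Val_\bz$ with
$\phi_k(\bu)+P_k\rho>\ell(\bu)$, where $\rho=\rho_\bz(\bu)$.

The tuple $\bv^k$ also lies in $\Val_\bz$. It satisfies
$\phi_k(\bv^k)=\ell(\bv^k)$ and $v_j^k(I_{Y_{k,j}})>0$. Apply Lemma
\ref{lem:add} to $\bu$ and a large multiple of $\bv^k$, with the ideals
$(f_\nu-f_\nu(z_j))$ and the nonzero $I_{Y_{k,j}}$. We obtain
$\bu'\in\Val_\bz$ with
\begin{equation}\label{eq:uprime}
\phi_k(\bu')+P_k\rho>\ell(\bu'),\qquad \rho_\bz(\bu')\ge\rho,\qquad
u'_j(I_{Y_{k,j}})\ge m_k\rho\ \text{ for all }j.
\end{equation}

For $0<\lambda\le m_k$, let $E^\lambda\subseteq E_k$ consist of those $s$ such
that, for every $j$, the Taylor series of $s|_{Y_{k,j}}$ at $\pi(z_j)$ contains
no monomial of weight less than $\lambda$. Its codimension is at most
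$\sum_j\mu_j(\lambda)$. Let $0\neq s\in E^\lambda$. Near $z_j$, the ideal
$\fii(s)$ is contained in the ideal generated by $I_{Y_{k,j}}$ and by the
monomials of weight at least $\lambda$ in the chosen coordinates. So
(\ref{eq:uprime}) gives $\bu'(\fii(s))\ge\lambda\rho$. Computing $T_k$ on a
basis adapted to the $E^\lambda$, we find
$$T_k(\bu')\ \ge\ \rho\int_0^{m_k}\dim E^\lambda\,d\lambda\ \ge\ \rho\,\sigma_k.$$
Together with (\ref{eq:uprime}), this yields
$$\phi_{k+1}(\bu')+P_{k+1}\,\rho>\ell(\bu').$$

Thus $\bz$ is $(\phi_{k+1},P^+)$-singular, where $P^+=\max\{P_{k+1},0\}$. By
Lemma \ref{lem:special}, so is every point of $C_k$, and in particular every
point of $C_{k+1}$. Now $\bx\in C_{k+1}$, and $\phi_{k+1}\le\ell$ on
$\Val_\bx$. This forces $P^+>0$, and proves (\ref{eq:claim}) for $k+1$.

From $P_{k_*}>0$ and (\ref{eq:cost}) we conclude that
\begin{equation}\label{eq:total}
\Theta:=\sum_{k<k_*}t_k\kappa_k<(1+\epsilon)^2W.
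\end{equation}

\medskip

\noindent{\it Step 3: producing sections.}
Let $\bv=\bv^{k_*}$, scaled so that $\ell(\bv)=1$. Define the degree of
$s\in E_k$ as the least $m$ with $s\in R_m|_{Z_k}$. In each $E_k$ choose a
basis adapted both to $\bv$ and to the filtration by degree. The ideal
$\fii(s)$ is generated by elements of degree at most $\deg s+\delta^{(k)}$, and
these numbers add up over the basis to $\kappa_k$.

List the ideals $\fii(s)$ from all the bases as $\fa_1,\dots,\fa_q$. Let
$\delta_l$ be the degree bound just given for $\fa_l$, and put
$\beta_l=\bv(\fa_l)$. Put $c^0_l=t_k$ if $\fa_l$ comes from the $k$-th block.
By (\ref{eq:trace}) and (\ref{eq:state}),
\begin{equation}\label{eq:final}
\beta\cdot c^0=1,\qquad \delta\cdot c^0=\Theta,\qquad
\sum_lc^0_l\,\bu(\fa_l)\le\ell(\bu)\quad(\bu\in\Val_\bx).
\end{equation}

Let $\fm\subset R$ be the ideal of $S$, generated by elements of some
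$R_{m_S}$. We have $\bv(\fm)>0$, because each $v_j$ is centred at $x_j$. Using
(\ref{eq:total}), choose $\Theta'>\Theta$ and then an integer
$\Lambda>\Theta'$ such that
\begin{equation}\label{eq:room}
\Theta'+\theta\,m_S<(1+\epsilon)^2W,\qquad\text{where }\
\theta=\frac{\Theta'}{\Lambda\,\bv(\fm)}.
\end{equation}
Put $b_l=\max\{\Lambda\beta_l-\delta_l,0\}$ and $\lambda=\Lambda-\Theta'>0$.
Then $b\cdot c^0\ge\Lambda-\Theta>\lambda$.

If condition (i) of Lemma \ref{lem:minimax} held at every $x_j$, the resulting
tuple would violate (\ref{eq:final}). So it fails at one of the points, say
$x_1$. By the lemma, there is $c\ge0$ with $b\cdot c=\lambda$ such that $\fa^c$
is klt at $x_1$. We may take $c_l=0$ whenever $b_l=0$, and then
$$\Lambda\,(\beta\cdot c)-\delta\cdot c=\Lambda-\Theta'.$$
The klt condition gives
$\beta\cdot c\le\sum c_lv_1(\fa_l)<\ell(v_1)\le1$. Hence
\begin{equation}\label{eq:c}
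\delta\cdot c<\Theta',\qquad \beta\cdot c\ge1-\Theta'/\Lambda .
\end{equation}

View the generators of $\fa_l$ and $\fm$ as sections of $A^{\otimes\delta_l}$
and $A^{\otimes m_S}$. This extends these ideals to $M$. Let
$\cJ=\cJ(\fa^c\,\fm^\theta)$. For every $j$, (\ref{eq:c}) gives
$$\sum_lc_lv_j(\fa_l)+\theta\,v_j(\fm)\ \ge\ 1\ \ge\ \ell(v_j),$$
so $x_j$ lies in the zero set of $\cJ$. The point $x_1$ is isolated in this
set, since $\fa^c$ is klt near $x_1$ and $\fm$ is trivial off $\pi^{-1}(S)$.
All our ideals are generated on $U$ by $G$-invariant functions. Therefore the
zero set of $\cJ$ contains $\pi^{-1}(S)$, and every point of $G\cdot x_1$ is
isolated in it.

By (\ref{eq:room}), (\ref{eq:c}) and Nadel vanishing, the map
$$H^0(M,F)\longrightarrow H^0(M,F\otimes\cO_M/\cJ)$$
is surjective. Thus $F$ has sections with arbitrary values on $G\cdot x_1$ that
vanish on the rest of $\pi^{-1}(S)$. Hypothesis (\ref{eq:hyp}) also holds for
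$S\setminus\{\pi(x_1)\}$, and induction on $r$ completes the proof. \qed

\bigskip

\noindent{\it Proof of Corollary \ref{cor:points}.}
Apply Theorem \ref{thm:crit} to the trivial group, with $F=K_M+kA$ and weights
$(r,1,\dots,1)$. Their sum is $n+r-1<k$. \qed

\bigskip

\noindent{\it Proof of Corollary \ref{cor:num}.}
Apply Theorem \ref{thm:crit} to the trivial group, with $S=\{x\}$ and
$F=K_M+A$. Take $w_1=\dots=w_{n-1}=1/n$ and $w_n=n^{n-1}/A^n$. Then
(\ref{eq:hyp}) holds, and the sum of the weights is less than $1$. \qed

\end{document}
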